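\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\dbm}{\overline\partial_M}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mh}[1]{\medskip\noindent{\bf #1.}}

\title[CR vector bundles and CR embeddings]{The CR vector bundle problem: dimension five, sharp regularity, and local embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a CR vector bundle over a strongly pseudoconvex $C^2$ hypersurface in $\cc^n$ has local CR frames for every $n\geq3$. The case $n=3$ is new. If the connection form is of H\"older--Zygmund class $\Lambda^a$, $0<a\leq\infty$, and the hypersurface is also of class $\Lambda^{a+1}$, there is a CR frame of class $\Lambda^{a+1/2}$. The range of $n$ and the gain of $1/2$ are optimal.

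The proof replaces the local homotopy formula, which does not exist for $n=3$, by an estimate with two exponential weights. With the same estimate we prove that every smooth strongly pseudoconvex CR manifold of dimension five is locally embeddable in $\cc^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our main result is the following.

\begin{thm}\label{main}
Let $n\geq3$, and let $M\subset\cc^n$ be a strongly pseudoconvex real hypersurface of class $C^2$. Let $\omega$ be an $r\times r$ matrix of bounded measurable $(0,1)$-forms on $M$ with $\dbm\omega=\omega\wedge\omega$.
\begin{itemize}
\item[a)] Every point of $M$ has a neighborhood on which the equation $\dbm A=-A\omega$ has an invertible solution $A\in C^{1/2}$.
\item[b)] If also $\omega\in\Lambda^a$ and $M\in\Lambda^{a+1}$, where $0<a\leq\infty$, then $A$ can be chosen in $\Lambda^{a+1/2}$.
\end{itemize}
\end{thm}

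The equations are understood weakly. The H\"older--Zygmund class $\Lambda^a$ contains $C^a$, and equals it unless $a$ is an integer.

For $n\geq4$ the problem was solved by Webster~\cite{We3}, and its regularity was studied in~\cite{MM2,GW1,GW2}. The best previous result known to us is that of Gong and Webster~\cite[Theorem 1.1]{GW2}. For $n\geq4$ they obtain a) for continuous $\omega$. They obtain $A\in C^a$ when $\omega\in C^a$ and $M\in C^{a+2}$, and $A\in C^{k+1/2}$ when $k$ is a positive integer, $\omega\in C^k$ and $M\in C^{k+5/2}$.

Theorem~\ref{main} adds the five-dimensional case and gives the gain of $1/2$ for all $a$. Beyond $C^2$, it asks of $M$ only that the bundle $T^{0,1}M$ be of the same class as $\omega$. The theorem is false for $n=2$, and the exponent $a+1/2$ cannot be increased for any finite $a\geq0$; see Appendix~\ref{examples}.

Geometrically, $\omega$ is the $(0,1)$ part of the connection form of a complex vector bundle in a frame $e$. The hypothesis says that the $(0,2)$ part of the curvature is zero, and the conclusion says that $Ae$ is a frame of CR sections. The question therefore makes sense over an abstract CR manifold. In the smooth category we can drop the assumption that $M$ lies in $\cc^n$, since our method also solves the remaining case of the local embedding problem.

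\begin{thm}\label{embed}
Let $M$ be a $C^\infty$ strongly pseudoconvex CR manifold of hypersurface type and of dimension $2n-1\geq5$. Every point of $M$ has a neighborhood that admits a $C^\infty$ CR embedding into $\cc^n$.
\end{thm}

The two theorems together give the following.

\begin{cor}
Every $C^\infty$ CR vector bundle over such a manifold has $C^\infty$ local CR frames.
\end{cor}

Theorem~\ref{embed} is due to Kuranishi~\cite{Ku} in dimensions at least nine and to Akahori~\cite{Ak} in dimension seven. Other proofs and refinements are in~\cite{We2,Ca,MM1,GW3}. It is false in dimension three, by Nirenberg~\cite{Ni}. In dimension five it was known for compact manifolds, by Boutet de Monvel~\cite{BM}, and the local problem is listed as unsettled in~\cite{Go3}. We do not study the embedding of finitely smooth structures here.

\medskip

We now explain the method. The proofs of Webster and of Gong--Webster are rapid iterations based on Henkin's local homotopy formula. For $(0,1)$-forms and $n=3$ that formula has an additional term~\cite{We1}, and Nagel and Rosay~\cite{NR} showed that no local homotopy formula exists. Two linear results of Henkin~\cite{He} do remain valid for $n=3$. There is a homotopy formula on a \emph{compact} strictly convex hypersurface. Also, \emph{closed} forms are exact on its caps $\{t<\rho\}$, where $t=\RE z^n$; see also Shaw~\cite{Sh}.

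We conjugate these two results by two different holomorphic exponentials, in the spirit of Carleman's method. Suppose that on a cap
\[
|\varphi|\leq\epsilon e^{-\lambda(\rho-t)},\qquad
|\dbm\varphi|\leq\epsilon e^{-\frac32\lambda(\rho-t)}.
\]
Proposition~\ref{key} gives $\varphi=\dbm u+R$ on a slightly smaller cap, with
\[
|u|\leq C\lambda^s\epsilon e^{-\lambda(\rho-t)},\qquad
|R|\leq C\lambda^s\epsilon e^{-\frac32\lambda(\rho-t)}.
\]
In both nonlinear problems $\dbm\varphi$ is quadratic in the error $\varphi$, so the second hypothesis is available. At the edge of the cap the new error $R$ is no smaller than $\varphi$, but it decays faster toward the interior. Thus $\lambda$ grows geometrically during the iteration, and a summable shrinking of the caps turns this growth into rapid convergence. For Theorem~\ref{embed} we combine this with a Nash--Moser scheme modeled on~\cite{We2}, in which the smoothing parameter now depends on the point.

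Part b) of Theorem~\ref{main} is proved after a solution has been found, by multiplying that solution by a CR matrix. We split a function on $M$ into its two Bochner--Martinelli transforms and gain $1/2$ derivative on each side of $M$. For $\db$ on domains, it was shown by Gong~\cite{Go1,Go2} and Shi--Yao~\cite{SY} that such a gain needs only a $C^2$ boundary, and Gong~\cite{Go3} applied this to bundles over domains. We prove the localized version that we need.

\section{Notation and interpolation}\label{notation}

Throughout, $n\geq3$, $S$ is the unit sphere of $\cc^n$, $o=(0,\dots,0,-1)$, and $t=\RE z^n$. We call $M$ \emph{nearly spherical} if
\[
M=F(S),\qquad \|F-\id\|_{C^2(S)}\leq\epsilon_0.
\]
Here $\epsilon_0>0$ is small and depends only on $n$. In particular, $F$ is $2$-Lipschitz, the principal curvatures of $M$ lie in $[1/2,2]$, and $M$ bounds a convex domain $D$ containing $\{|z|<1/2\}$. Put $M_\rho=M\cap\{t<\rho\}$. In Sections~\ref{henkin}--\ref{gain}, $M$ is nearly spherical and the constants $C$ are independent of $M$. We write $|f|_k$ for the pointwise maximum of the moduli of the derivatives of $f$ of order at most $k$, and $\|f\|_{B,k}=\sup_B|f|_k$.

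\mh{Zygmund classes}
A bounded continuous function on a convex domain is in $\Lambda^a$, $0<a<\infty$, if for some integer $k>a$ its $k$-th differences with step $y$ are $O(|y|^a)$. We set $\Lambda^\infty=C^\infty$. We use the following standard local facts. The class $\Lambda^a$ is an algebra, stable under composition with smooth functions. Functions of class $\Lambda^a$ extend across Lipschitz boundaries, and restrict to $\Lambda^a$ functions on hypersurfaces of class $\Lambda^b$ if $b>\max(a,1)$. Finally, by the Hardy--Littlewood lemma, a smooth function $u$ on one side of $M$ is $\Lambda^a$ up to $M$ if $|\nabla^ku|\leq C\dist(\cdot,M)^{a-k}$ for some $k>a$.

\mh{Weak derivatives}
A $(0,q)$-form on $M$ is a section of $\bigwedge^q(T^{0,1}M)^*$. The equation $\dbm\varphi=f$ on an open set $U\subset M$ means that
\[
\int_Mf\wedge\gamma=(-1)^{q+1}\int_M\varphi\wedge\db\gamma
\]
for all smooth $(n,n-q-2)$-forms $\gamma$ on $\cc^n$ with $M\cap\supp\gamma\Subset U$. Let $\mathcal B(U)$ be the class of bounded forms $\varphi$ with $\dbm\varphi$ bounded.

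In graph coordinates $\dbm$ has $C^1$ coefficients. By Friedrichs' lemma, each $\varphi\in\mathcal B$ is locally the $L^1$ limit of uniformly bounded restrictions $\varphi_j$ of smooth forms, with $\dbm\varphi_j\to\dbm\varphi$ in $L^1$; compare~\cite[Appendix B]{GW2}. The $\varphi_j$ converge uniformly if $\varphi$ is continuous. Hence the product rule holds in $\mathcal B$, and so does the chain rule for continuous functions in $\mathcal B$. In particular, if $A\in\mathcal B$ is continuous and invertible, the change of frame
\begin{equation}\label{gauge}
\omega\longmapsto(\dbm A+A\omega)A^{-1}
\end{equation}
preserves the condition $\dbm\omega=\omega\wedge\omega$.

\mh{Counting derivatives}
This paragraph and Section~\ref{local} are needed only for Theorem~\ref{embed}. Suppose that
\begin{equation}\label{C4}
F\in C^\infty(S),\qquad \|F-\id\|_{S,4}\leq\epsilon_0.
\end{equation}
We pull functions on $M$ back to $S$. We represent forms by their coefficients in local frames of $T^{0,1}M$ that are smooth functions of the $1$-jet of $F$. On a ball $B=B(x,\ell)\subset S$ with $\ell\leq1$, the rescaled interpolation inequality~\cite[Appendix A]{Ho2} reads
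\begin{equation}\label{interp}
\|f\|_{B,i}\leq C_k\ell^{-k}\|f\|_{B,0}^{1-i/k}\|f\|_{B,k}^{i/k},\qquad 0\leq i\leq k.
\end{equation}

Consider a product of a fixed smooth function of the $4$-jets of $F$ at $\xi$ and $x$ with derivatives of $F$, at $\xi$ or $x$, of orders $4+k_1,4+k_2,\dots$, where $k_i\geq0$ and $\sum k_i\leq k$. A finite sum of such products is said to have \emph{excess $k$}. Excess is additive in products, and a differentiation raises it by at most one. Applying \eqref{interp} to $f$ and to the fourth derivatives of $F$ gives
\begin{equation}\label{tame}
\|f\|_{B,i}\sup_{B\times B}|b|\leq C\ell^{-s}\bigl(\|f\|_{B,k}+\|f\|_{B,0}\|F\|_{B,k+4}\bigr)
\end{equation}
whenever $b$ has excess $k-i$. Here $C$ and $s$ are independent of $f$, $F$ and $B$.

\section{Henkin's kernels on a convex hypersurface}\label{henkin}

The results of this section are essentially Henkin's~\cite{He}. Let $\nu$ be the complex conjugate of the outer unit normal of $M$, extended as a $C^1$ map. With $z\cdot w=\sum z^jw^j$, put
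\[
\Phi^+=\nu(\zeta)\cdot(\zeta-z),\qquad \Phi^-=\nu(z)\cdot(\zeta-z),
\]
\[
\eta^0=\frac{d\zeta^n}{2\pi i(\zeta^n-z^n)},\qquad
\eta^+=\frac{\nu(\zeta)\cdot d\zeta}{2\pi i\,\Phi^+},\qquad
\eta^-=\frac{\nu(z)\cdot d\zeta}{2\pi i\,\Phi^-},
\]
\[
\Omega^{i_1\dots i_l}=\eta^{i_1}\wedge\dots\wedge\eta^{i_l}\wedge
\sum_{k_1+\dots+k_l=n-l}(\db\eta^{i_1})^{k_1}\wedge\dots\wedge(\db\eta^{i_l})^{k_l}.
\]
Here $\db$ acts on both variables. A subscript $q$ denotes the part of degree $q$ in $d\ov z$. For a $(0,1)$-form $\varphi$ and a $(0,2)$-form $f$, define
\[
P\varphi=\pm\int_M\Omega_0^{+-}\wedge\varphi,\qquad
Qf=\pm\int_M\Omega_1^{+-}\wedge f,\qquad
Nf=\pm\int_M\Omega_0^{0+-}\wedge f.
\]
We take the tangential part of $Qf$, and we use $Nf(z)$ only when $\zeta^n\neq z^n$ on $\supp f$. The signs depend on orientation conventions and play no role in the estimates.

The coefficients of the kernels of $P$ and $Q$ have the form
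\begin{equation}\label{kernel}
\frac{b(\zeta,z)}{(\Phi^+)^{n-q}(\Phi^-)^q},
\end{equation}
with $q=1$ and $q=2$ respectively. Here $b$ is a smooth function of the $2$-jets of $F$ at the two points, and it contains a component of $\nu(\zeta)-\nu(z)$ as a factor in each term. For $P$ it depends on $z$ only through $\nu(z)$.

On $M\times M$, strict convexity gives $\pm\RE\Phi^\pm\approx|\zeta-z|^2$. Also $|\Phi^+-\Phi^-|\leq C|\zeta-z|^2$. Hence
\begin{equation}\label{dist}
|\Phi^+|\approx|\Phi^-|\approx d(\zeta,z):=|\zeta-z|^2+|\IM\Phi^-|.
\end{equation}
Thus $d(\zeta,z)\approx d(z,\zeta)$, and \eqref{kernel} is $O(d^{1/2-n})$. The set $\{\zeta\in M: d(\zeta,z)\leq\sigma\}$ has measure at most $C\sigma^n$. Summing over dyadic shells, we get
\begin{equation}\label{shell}
\int_{d\leq\sigma}d^{1/2-n}\leq C\sigma^{1/2},\qquad
\int_{d\geq\sigma}d^{-1/2-n}\leq C\sigma^{-1/2}.
\end{equation}

\begin{lemma}\label{global}
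We have $\|P\varphi\|_{C^{1/2}}\leq C\|\varphi\|_{L^\infty}$ and $\|Qf\|_{L^\infty}\leq C\|f\|_{L^\infty}$. For every $(0,1)$-form $\varphi\in\mathcal B(M)$,
\begin{equation}\label{hf}
\varphi=\dbm P\varphi+Q\dbm\varphi\quad\text{on }M.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{shell}, $P$ and $Q$ are bounded on $L^\infty$ and on $L^1$. The $z$-gradient of the kernel of $P$ is $O(d^{-1/2-n})$. Join $z_1$ to $z_2$ by a curve in $M$ of length at most $C\sigma$, where $\sigma=|z_1-z_2|$. Along this curve $d(\zeta,\cdot)$ varies by at most $C_1\sigma$. On $\{d(\zeta,z_1)\leq2C_1\sigma\}$ estimate the kernels at $z_1$ and $z_2$ separately. On the complement use the gradient bound. By \eqref{shell}, each part contributes at most $C\sigma^{1/2}\|\varphi\|_{L^\infty}$ to $|P\varphi(z_1)-P\varphi(z_2)|$.

Henkin's homotopy formula holds for smooth $(0,q)$-forms, $1\leq q\leq n-2$, on the boundary of a bounded smooth strictly convex domain; see~\cite{He} or~\cite[Chapter 11]{CS}. For $q=1$ it is \eqref{hf}. If $F$ is only $C^2$, approximate it in $C^2$ by smooth maps. The kernels converge locally uniformly off the diagonal and are uniformly integrable by \eqref{shell}. So \eqref{hf} holds for restrictions of smooth forms. Friedrichs' lemma and the $L^1$ bounds extend it to $\mathcal B(M)$.
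\end{proof}

\begin{lemma}\label{poincare}
Let $\psi$ be a bounded $(0,1)$-form on $M$ with $\dbm\psi=0$. Let $\chi$ be a smooth function of $t$ that equals $1$ for $t\leq\rho$. Then
\[
\psi=\dbm\bigl\{P(\chi\psi)+N(\dbm\chi\wedge\psi)\bigr\}\quad\text{on }M_\rho.
\]
\end{lemma}

\begin{proof}
The form $f=\dbm(\chi\psi)=\dbm\chi\wedge\psi$ is supported in the compact convex set $K=\ov D\cap\{t\geq\rho\}$. By \eqref{hf}, it suffices to prove $Qf=\dbm Nf$ on each open $V\Subset M_\rho$.

For $z\in\ov V$, the functions $\zeta^n-z^n$ and $\Phi^-$ have no zeros on $K$, and $\Phi^+$ has none on $K\cap M$. This remains true when $\nu$ is replaced by a smooth map close to it in $C^1$. On $V$, both $Qf$ and $Nf$ converge uniformly under such an approximation. We may therefore assume that $\nu$ is smooth. Koppelman's identity~\cite[p.~263]{CS} gives, near $(K\cap M)\times\ov V$,
\[
\db_z\Omega_0^{0+-}+\db_\zeta\Omega_1^{0+-}=-\Omega_1^{+-}+\Omega_1^{0-}-\Omega_1^{0+}.
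\]
We integrate against $f$ and show that three of the terms give zero.

Since $f$ is exact on all of $M$, it annihilates every smooth $\db$-closed $(n,n-3)$-form on $\cc^n$. This disposes of $\db_\zeta\Omega_1^{0+-}$, once $\Omega_1^{0+-}$ has been cut off outside a neighborhood of $K\cap M$. Next, $\Omega_1^{0+}=0$ because $\eta^0$ and $\eta^+$ are holomorphic in $z$. Finally,
\[
\Omega^{0-}=\eta^0\wedge\eta^-\wedge(\db_z\eta^-)^{n-2},
\]
so $\Omega_1^{0-}=0$ for $n\geq4$. For $n=3$ it is, in $\zeta$, a holomorphic $(3,0)$-form near the convex set $K$. By the Oka--Weil theorem it is a uniform limit on $K$ of $(3,0)$-forms with holomorphic polynomial coefficients. These are annihilated by $f$.
\end{proof}

\section{Local $C^k$-estimates}\label{local}

We need estimates in which the high derivatives of $F$ are taken only near the point of evaluation. The change of variables below is the approximate Heisenberg transformation used in~\cite{GW2}.

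\begin{lemma}\label{Ck}
Assume \eqref{C4}. Let $B=B(x_0,\ell)$ and $2B=B(x_0,2\ell)$, where $\ell\leq\ell_0(n)$. Let $K$ be $P$ or $Q$, and let $f$ be bounded on $M$ and smooth on $2B$. Then $Kf$ is smooth on $B$, and
\[
\|Kf\|_{B,k}\leq C_k\ell^{-s_k}\bigl(\|f\|_{2B,k}+\|f\|_{L^\infty(M)}\|F\|_{2B,k+4}\bigr).
\]
The same holds for $N$ if $|\zeta^n-z^n|\geq\ell$ for $\zeta\in\supp f$ and $z\in F(B)$.
\end{lemma}

\begin{proof}
Write $\zeta=F(\xi)$ and $z=F(x)$, with $x\in B$. Suppose first that $f=0$ on $B(x_0,3\ell/2)$, or that the operator is $N$. Then each factor in the denominator has modulus at least $\ell^2/C$. We differentiate the kernel in $x$, which produces high derivatives of $F$ only at $x$, and apply \eqref{tame}. Using a cutoff, we may now assume that $f$ has compact support in $2B$.

Use the coordinates $x=(x',x'')\in\rr^{2n-2}\times\rr$ given by projection to $T_{x_0}S$, with the $x''$-axis along $ix_0$. For small $\ell_0$ and $\epsilon_0$, the map
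\[
\xi\longmapsto\xi_*=(\xi'-x',\IM\Phi^-)
\]
has Jacobian matrix close to the identity on $2B$. It is therefore a diffeomorphism onto its image, and $d\approx|\xi_*'|^2+|\xi_*''|$. Differentiation in $x_i$ with $\xi_*$ fixed is a vector field
\[
V_i=\pd_{x_i}+c_i(\xi,x)\cdot\pd_\xi,
\]
where $c_i$ is a smooth function of the $2$-jets of $F$. It annihilates $\IM\Phi^-$ and is tangent to the diagonal $\{\xi_*=0\}$.

The numerator $b$ in \eqref{kernel} vanishes on the diagonal, and $\Phi^\pm-i\IM\Phi^-$ vanishes there to second order. The $V_i$ preserve these orders of vanishing. By Taylor's theorem, for $|J|\geq1$,
\[
|V^Jb|\leq C|\xi-x|\sup|\pd_\xi V^Jb|,\qquad
|V^J\Phi^\pm|\leq C|\xi-x|^2\sup|\pd_\xi^2V^J\Phi^\pm|.
\]
The suprema are over $2B\times2B$, and the functions under them have excess $|J|$.

Change variables to $\xi_*$, differentiate under the integral, and change back. This replaces $\pd_{x_i}$ by the operator $V_i+\operatorname{div}_\xi c_i$ acting on the integrand. After at most $k$ such operations, each term is a product of factors
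\[
V^{J_0}f,\qquad \frac{V^{J_1}b}{(\Phi^+)^{n-q}(\Phi^-)^q},\qquad
\frac{V^J\Phi^\pm}{\Phi^\pm},\qquad V^{J'}\operatorname{div}_\xi c_i.
\]
The first two occur once, and the lengths of all the multi-indices add up to at most $k$. By \eqref{dist} and \eqref{tame}, each term is bounded by $d^{1/2-n}$ times the right side of the asserted inequality. In the variables $\xi_*$ this is an integrable majorant independent of $x$. It justifies the differentiation and proves the estimate.
\end{proof}

\section{Estimates with two weights}\label{weights}

From now on $X\lesssim Y$ means $X\leq C\lambda^sY$. The constants $C$ and $s$ may depend on the order of differentiation, but not on $\lambda,\rho,\epsilon,M$ or the form being estimated.

\begin{prop}\label{key}
Let $\lambda$ be large, $0\leq\rho\leq1/2$ and $0<\epsilon\leq1$. Let $\varphi\in\mathcal B(M_\rho)$ be a $(0,1)$-form with
\[
|\varphi|\leq\epsilon e^{-\lambda(\rho-t)},\qquad
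|\dbm\varphi|\leq\epsilon e^{-\frac32\lambda(\rho-t)}.
\]
Then $\varphi=\dbm u+R$ on $M_{\rho-3/\lambda}$, and on this set
\begin{equation}\label{key1}
|u|\lesssim\epsilon e^{-\lambda(\rho-t)},\qquad
|R|\lesssim\epsilon e^{-\frac32\lambda(\rho-t)},\qquad
\|u\|_{C^{1/2}}\lesssim\epsilon.
\end{equation}
If \eqref{C4} holds, $\varphi$ is smooth, and $t(F(x))\leq\rho-20/\lambda$, then $u$ is smooth near $x$ and
\begin{equation}\label{key2}
|u|_k(x)\lesssim\|\varphi\|_{B(x,4/\lambda),k+1}+\|F\|_{B(x,4/\lambda),k+4},\qquad k\geq0.
\end{equation}
\end{prop}

\begin{proof}
Take $\chi=\chi(t)$ with $0\leq\chi\leq1$ and $|\chi'|\leq C\lambda$, equal to $1$ for $t\leq\rho-2/\lambda$ and to $0$ for $t\geq\rho-1/\lambda$. Consider the holomorphic functions
\[
g=e^{\lambda(\rho-z^n)},\qquad h=e^{\frac32\lambda(\rho-z^n)}.
\]
Define, on all of $M$,
\begin{equation}\label{defR}
R=h^{-1}Q\bigl(h\,\dbm(\chi\varphi)\bigr),\qquad \psi=\chi\varphi-R.
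\end{equation}
On $\supp\chi'$ we have $|h|\leq e^3$. Hence $|h\,\dbm(\chi\varphi)|\leq C\lambda\epsilon$ on $M$, and Lemma~\ref{global} gives $|hR|\leq C\lambda\epsilon$. This is the estimate of $R$.

Formula \eqref{hf}, applied to $h\chi\varphi$, shows that $\psi=\dbm\{h^{-1}P(h\chi\varphi)\}$. Thus $\psi$ and $g\psi$ are closed. On $M_\rho$ we have $1\leq|g|\leq|h|$, so $|g\psi|\leq C\lambda\epsilon$ there. Put
\begin{equation}\label{defu}
u=g^{-1}\bigl\{P(\chi g\psi)+N(\dbm\chi\wedge g\psi)\bigr\}.
\end{equation}
By Lemma~\ref{poincare}, $\dbm u=\psi=\varphi-R$ on $M_{\rho-2/\lambda}$.

For $z\in M_{\rho-5/(2\lambda)}$ and $\zeta\in M\cap\supp\chi'$ we have $|\zeta^n-z^n|\geq1/(2\lambda)$. By \eqref{dist}, the kernel of $N$ and its $z$-gradient are $\lesssim1$ there; this kernel involves no derivative of $\nu(z)$. With Lemma~\ref{global} we obtain $\|gu\|_{C^{1/2}}\lesssim\epsilon$ on $M_{\rho-3/\lambda}$. On $\{t\leq\rho\}$, the function $g^{-1}$ is bounded by $1$ and is $\lambda$-Lipschitz. This proves \eqref{key1}.

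To prove \eqref{key2}, call its right side $Z$. Formulas \eqref{defR} and \eqref{defu} do not change if we divide $g$ and $h$ by their values at $F(x)$. These values have modulus at least $1$. So the forms to which $P,Q,N$ are applied still have sup norm $\lesssim1$ on $M$. On $B(x,4/\lambda)$, the new $g^{\pm1}$ and $h^{\pm1}$ are bounded, and their derivatives are these functions times polynomials in $\lambda$ and the derivatives of $F$. By \eqref{tame},
\[
\|h\,\dbm\varphi\|_{B(x,4/\lambda),k}\lesssim Z.
\]
Since $\chi=1$ on this ball, Lemma~\ref{Ck} and \eqref{tame} give
\[
\|R\|_{B(x,2/\lambda),k}+\|g\psi\|_{B(x,2/\lambda),k}\lesssim Z.
\]
A second application, to \eqref{defu}, gives $\|u\|_{B(x,1/\lambda),k}\lesssim Z$.
\end{proof}

\mh{The sequence of weights}
Both iterations use the same parameters. For a large number $\mu_0$, set
\[
\mu_j=(4/3)^j\mu_0,\qquad \lambda_j=9(3/2)^j\mu_0,\qquad
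\rho_0=\frac12,\qquad \rho_{j+1}=\rho_j-\frac{\mu_j}{4\lambda_j},
\]
\[
\phi_j(t)=\mu_j+\lambda_j(\rho_j-t).
\]
Then $\rho_j$ decreases to $1/4$. We have
\[
\phi_j=\tfrac54\mu_j+\lambda_j(\rho_{j+1}-t),\qquad
\phi_{j+1}=\tfrac43\mu_j+\tfrac32\lambda_j(\rho_{j+1}-t).
\]
Consequently
\begin{gather}
\mu_j+\tfrac32\lambda_j(\rho_j-t)=\phi_{j+1}(t)+\mu_j/24,\label{par1}\\
\phi_{j+1}(t)\geq\tfrac{16}{15}\phi_j(t)\quad\text{for }t\leq\rho_{j+1}.\label{par2}
\end{gather}
Also $\lambda_j\leq9\mu_j^2$. Thus, for given $C,s,c>0$,
\begin{equation}\label{absorb}
C\lambda_j^se^{-c\mu_j}\leq2^{-j}
\end{equation}
holds for all large $j$, and for all $j\geq0$ if $\mu_0$ is large. We will use the latter statement for only finitely many triples $C,s,c$.

\section{The $\frac12$-gain in Zygmund classes}\label{gain}

The next proposition improves a function by subtracting a CR function from it.

\begin{prop}\label{reg}
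Let $0<\alpha<1/2$. There is a linear operator $T$, defined on the functions $u\in C^\alpha(M)$ with $\dbm u\in C^\alpha$, such that
\[
\dbm Tu=\dbm u,\qquad
\|Tu\|_{C^\alpha}\leq C_\alpha\bigl(\|u\|_{C^\alpha}+\|\dbm u\|_{C^\alpha}\bigr).
\]
If $0<a<\infty$, and $M\in\Lambda^{a+1}$ and $\dbm u\in\Lambda^a$ near $p\in M$, then $Tu\in\Lambda^{a+1/2}$ near $p$.
\end{prop}

\begin{proof}
Let $\delta=\dist(\cdot,M)$. Constants implied by $O(\cdot)$ in this proof may depend on $u$, $M$ and $p$.

Let $\mathcal K_q$ be the Bochner--Martinelli--Koppelman kernels. Let $u^+$ and $u^-$ be the restrictions of $\int_Mu\,\mathcal K_0$ to $D$ and to $\cc^n\setminus\ov D$. By the classical Plemelj theorem, they extend to $M$ with $C^\alpha$ norms at most $C_\alpha\|u\|_{C^\alpha}$, and $u=u^+-u^-$ on $M$. Since $\db_z\mathcal K_0=-\db_\zeta\mathcal K_1$, we have off $M$
\[
f:=\db u^\pm=\pm\int_M\mathcal K_1\wedge\dbm u.
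\]
The coefficients of $f$ are sums of first derivatives of single layer potentials. Their densities are coefficients of $\dbm u$ times smooth functions of the normal. By Lemma~\ref{layer} and a partition of unity, for all large $k$,
\begin{equation}\label{fest}
|f|_k\leq C\|\dbm u\|_{C^\alpha}\delta^{\alpha-k}\ \text{ on }D,\qquad
|f|_k=O(\delta^{a-k})\ \text{ near }p.
\end{equation}
The second estimate holds on both sides of $M$.

\mh{The concave side}
Let $z\notin\ov D$ be near $p$. Let $e$ be a unit complex tangent vector at the point of $M$ closest to $z$. By strict convexity, $\delta(z+we)\geq(\delta(z)+|w|^2)/C$ for $w\in\cc$, $|w|\leq c$, where $c$ is small and fixed. Apply the Cauchy--Green formula to $\nabla^ku^-$ on this disc. The boundary circle stays away from $M$, so
\[
|\nabla^ku^-(z)|=O\Bigl(1+\int_0^c(\delta(z)+s^2)^{a-k}\,ds\Bigr)=O\bigl(\delta(z)^{a+1/2-k}\bigr).
\]
Thus $u^-$ is $\Lambda^{a+1/2}$ up to $M$ near $p$.

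\mh{The convex side}
Let $H$ be Henkin's integral operator on $D$, built from the Bochner--Martinelli kernel and $\eta^+$. For continuous $(0,1)$-forms $\varphi$ on $\ov D$ it satisfies
\[
\|H\varphi\|_{C^{1/2}(\ov D)}\leq C\|\varphi\|_{C^0(\ov D)},
\]
and $\db H\varphi=\varphi$ if $\varphi$ is closed; see~\cite{HR} and~\cite[\S2.2]{HL}. The constant depends only on the $C^2$ and convexity bounds of $D$. All $z$-derivatives of the kernels of $H$ are bounded where $|\zeta-z|$ is bounded below.

We decompose $f$ by means of the holomorphic maps $\tau_s(z)=e^{-s}z$. By convexity, $\delta(\tau_sz)\geq\min(s,1)/C$ for $z\in\ov D$ and $s>0$. Choose a bounded, rapidly decreasing function $\beta_0$, supported in $[2,\infty)$, whose integral is $1$ and whose moments of positive order vanish~\cite[Chapter VI, \S3.2]{St}. For $j\geq1$ let $\beta_j(s)=\beta_0(s)-\frac12\beta_0(s/2)$. Define
\[
f_j=\int\tau^*_{2^{-j}(s-1)}f\ \beta_j(s)\,ds,\qquad j\geq0.
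\]
These forms are smooth and closed near $\ov D$. Locally uniformly in $D$,
\begin{equation}\label{telescope}
\sum_{j=0}^J\tau_{2^{-j}}^*f_j=\int\tau^*_{2^{-J}s}f\ \beta_0(s)\,ds\longrightarrow f.
\end{equation}

Fix $z\in\ov D$ near $p$, and let $G(\sigma)=\nabla^l(\tau_\sigma^*f)(z)$. By \eqref{fest}, $G^{(k)}(\sigma)=O(2^{j(k+l-a)})$ for $\sigma\geq2^{-j}$ and large $k$. By Taylor's formula at $\sigma=2^{-j}$, the function $G(2^{-j}(s-1))$ is, for $s\geq2$, a polynomial in $s$ plus $O(s^k2^{j(l-a)})$. For $j\geq1$, $\beta_j$ annihilates the polynomial. The same argument applies on all of $\ov D$ with $\alpha$ in place of $a$, and $f_0$ is estimated directly. Hence
\begin{equation}\label{pieces}
|f_j|\leq C\|\dbm u\|_{C^\alpha}2^{-j\alpha}\ \text{ on }\ov D,\qquad
\nabla^lf_j=O(2^{j(l-a)})\ \text{ near }p.
\end{equation}
So the series
\[
v=\sum_{j\geq0}(Hf_j)\circ\tau_{2^{-j}}
\]
converges in $C^{1/2}(\ov D)$, with norm at most $C\|\dbm u\|_{C^\alpha}$. By \eqref{telescope}, $\db v=f$.

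We claim that $v\in\Lambda^{a+1/2}$ near $p$. Let $\chi$ be a cutoff with small support, equal to $1$ near $p$. Write $Hf_j=w_j+e_j$, where $w_j=H(\chi f_j)$. Near $p$ each derivative of $e_j$ is $O(2^{-j\alpha})$, so the $e_j$ contribute a smooth function to $v$. For $k>a+1/2$, \eqref{pieces} and $\db w_j=f_j-\db e_j$ give
\[
\|w_j\|_{C^{1/2}}=O(2^{-ja}),\qquad \nabla^k\db w_j=O(2^{j(k-a)})\ \text{ near }p.
\]
At the center of a ball of radius $\ell$ in $\cc^n$ one has
\[
|\nabla^kw|\leq C_k\bigl(\ell^{-k}\operatorname{osc}w+\ell\sup|\nabla^k\db w|\bigr).
\]
This follows by applying the Bochner--Martinelli formula to a cutoff times $\nabla^kw$, and integrating by parts in the term where the cutoff is differentiated. Taking $\ell=2^{-j}/C$, we get $\nabla^k(w_j\circ\tau_{2^{-j}})=O(2^{j(k-a-1/2)})$ on $\ov D$ near $p$. There the $k$-th differences of $\sum w_j\circ\tau_{2^{-j}}$ with step $y$ are therefore
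\[
O\Bigl(\sum_j\min\bigl\{|y|^{1/2}2^{-ja},\ |y|^k2^{j(k-a-1/2)}\bigr\}\Bigr)=O(|y|^{a+1/2}).
\]
This proves the claim.

Now put $Tu=(v-u^-)|_M$. This definition does not involve $a$ or $p$. The function $u^+-v$ is holomorphic in $D$ and continuous on $\ov D$, so its boundary value $u-Tu$ is CR. The norm bound and the regularity of $Tu$ follow from those of $v$ and $u^-$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

In this section constants may also depend on the rank $r$.

\mh{Dilation}
Choose holomorphic coordinates $z=(z',x^n+iy^n)$, centered at the given point, in which $M$ is the graph
\[
y^n=|z'|^2+\hat r(z',x^n)
\]
and the $2$-jet of $\hat r$ vanishes at $0$. Write $\omega=\sum_{i<n}\omega_{\ov i}\,d\ov{z^i}$, and pull back by $(z',z^n)\mapsto(\kappa z',\kappa^2z^n)$. As $\kappa\to0$, on bounded sets, the new $\hat r$ tends to $0$ in $C^2$ and the new $\omega$ tends to $0$ in $L^\infty$. It also tends to $0$ in $C^\alpha$ if $\omega\in C^\alpha$ and $0<\alpha<1$.

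Apply the Cayley transform that maps the hyperquadric $y^n=|z'|^2$ onto $S\setminus\{-o\}$ and $0$ to $o$. Cut off the resulting perturbation of $S$ near $-o$. We may then assume that $M$ is nearly spherical, that the given point is $o$, and that the hypotheses of the theorem hold on $M_{1/2}$. The norms of $\omega$ just mentioned are as small as we please.

\mh{Proof of a)}
Fix a large $\mu_0$. We may assume that $\epsilon=e^{\mu_0+3\lambda_0}\|\omega\|_{L^\infty}$ lies in $(0,1]$. Starting from $\omega_0=\omega$, we construct forms $\omega_j$ with
\begin{equation}\label{indvb}
\dbm\omega_j=\omega_j\wedge\omega_j,\qquad |\omega_j|\leq\epsilon e^{-\phi_j}\quad\text{on }M_{\rho_j}.
\end{equation}
This holds for $j=0$. Given \eqref{indvb}, we have
\[
|\dbm\omega_j|\leq C\epsilon e^{-2\phi_j}\leq\epsilon e^{-\mu_j}e^{-\frac32\lambda_j(\rho_j-t)}.
\]
Apply Proposition~\ref{key} to each entry of $\omega_j$, with parameters $\lambda_j$, $\rho_j$ and $\epsilon e^{-\mu_j}$. Since $\lambda_j(\rho_j-\rho_{j+1})=\mu_j/4\geq3$, we obtain $\omega_j=\dbm u_j+R_j$ on $M_{\rho_{j+1}}$. By \eqref{par1},
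\[
|u_j|\lesssim\epsilon e^{-\phi_j},\qquad
|R_j|\lesssim\epsilon e^{-\phi_{j+1}-\mu_j/24},\qquad
\|u_j\|_{C^{1/2}}\lesssim\epsilon e^{-\mu_j}.
\]
By \eqref{absorb}, $A_j=I-u_j$ has a uniformly bounded inverse, and $\|u_j\|_{C^{1/2}}\leq2^{-j}\epsilon$. The change of frame \eqref{gauge} by $A_j$ produces
\[
\omega_{j+1}=(R_j-u_j\omega_j)A_j^{-1},\qquad
|\omega_{j+1}|\lesssim\epsilon e^{-\phi_{j+1}-\mu_j/24}.
\]
Now \eqref{absorb} gives \eqref{indvb} for $j+1$.

The products $\Pi_j=A_j\cdots A_0$ converge in $C^{1/2}(M_{1/4})$ to a matrix $A_*$ with
\begin{equation}\label{Astar}
\|A_*-I\|_{C^{1/2}(M_{1/4})}\leq C\|\omega\|_{L^\infty}.
\end{equation}
So $A_*$ is invertible when $\omega$ is small. By induction, $\dbm\Pi_j+\Pi_j\omega=\omega_{j+1}\Pi_j$. The right side tends to $0$ uniformly, and hence $\dbm A_*=-A_*\omega$.

\mh{Proof of b)}
Fix $0<\alpha<\min(a,1/2)$. Let $\chi(t)$ equal $1$ for $t\leq0$ and $0$ for $t\geq1/8$. Define $W=\chi(A_*-I)$ on all of $M$. Then $\dbm W=(A_*-I)\dbm\chi-\chi A_*\omega$, and \eqref{Astar} gives
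\[
\|W\|_{C^\alpha}+\|\dbm W\|_{C^\alpha}\leq C\|\omega\|_{C^\alpha}.
\]
Consider the Banach space of $r\times r$ matrices $G$ of CR functions of class $C^\alpha(M)$. For such $G$ we have $\dbm(GW)=G\,\dbm W$. By Proposition~\ref{reg}, the affine map
\[
G\longmapsto I-GW+T(GW)
\]
sends this space to itself, and its linear part has norm at most $C\|\omega\|_{C^\alpha}$. For small $\omega$ it has a fixed point $G$ close to $I$. Put
\[
A=G(I+W)=I+T(GW).
\]
On $M_0$ we have $A=GA_*$. Thus $A$ is an invertible solution there, and
\[
\dbm(GW)=\dbm A=-A\omega.
\]
Suppose that $A$ is locally $\Lambda^b$ on $M_0$ for some finite $b$ with $0<b\leq a$. Then so is $A\omega$, and Proposition~\ref{reg} shows that $A$ is locally $\Lambda^{b+1/2}$ on $M_0$. Start with $b=\alpha$ and repeat, replacing $b$ by $\min(a,b+1/2)$. This gives $A\in\Lambda^{a+1/2}$ locally on $M_0$, also when $a=\infty$. \qed

\section{Proof of Theorem~\ref{embed}}

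\mh{Dilation}
Near the given point there are coordinates $(z',x^n)$ in which the $(0,1)$ vectors are spanned by
\[
\pd_{\ov{z^\alpha}}-iz^\alpha\pd_{x^n}+\sum_{\beta<n}a_\alpha^\beta\pd_{z^\beta}+b_\alpha\pd_{x^n},\qquad \alpha<n,
\]
with $a_\alpha^\beta(0)=0$ and $b_\alpha=O(|z'|^2+|x^n|^2)$. This is the usual initial normalization; see~\cite{We2,GW3}. Under the dilations $(\kappa z',\kappa^2x^n)$ the structure converges to that of the hyperquadric, in $C^\infty$ on bounded sets.

Transfer it to $S$ by the Cayley transform, and let $w^\beta$ be the functions on $S\setminus\{-o\}$ that correspond to $\ov{z^\beta}$, $\beta<n$. Near $\Sigma=S\cap\{t\leq3/4\}$, the structure is now spanned by vector fields $L_\alpha$ with $L_\alpha w^\beta=\delta_\alpha^\beta$. Their brackets lie in their span and annihilate the $w^\beta$, so $[L_\alpha,L_\beta]=0$. As $\kappa\to0$, the $L_\alpha$ stay bounded in every $C^k(\Sigma)$, and $L_\alpha z\to0$ uniformly on $\Sigma$. The constants below may depend on these $C^k$ bounds, but not on $\kappa$. We seek an embedding $F$ with $L_\alpha F=0$ near $o$.

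\mh{The error}
Let $F$ satisfy \eqref{C4}. From now on $M$ denotes $F(S)$, with the CR structure induced from $\cc^n$. On $\Sigma$ the forms $dF^l,dw^\alpha$ are a complex coframe. Let $Y_l,X_\alpha$ be the dual frame; its coefficients are smooth functions of the $1$-jet of $F$. The $X_\alpha$ commute and span $T^{0,1}M$. With $E_\alpha=L_\alpha F$, we have
\begin{equation}\label{LX}
L_\alpha=X_\alpha+\sum_lE_\alpha^lY_l.
\end{equation}
We regard $E$ as the $\cc^n$-valued $(0,1)$-form on $M$ with $E(X_\alpha)=E_\alpha$. Since $L_\alpha E_\beta=L_\beta E_\alpha$,
\begin{equation}\label{quad}
\dbm E(X_\alpha,X_\beta)=\sum_l\bigl(E_\beta^lY_lE_\alpha-E_\alpha^lY_lE_\beta\bigr),
\qquad |\dbm E|\leq C|E|\,|E|_1.
\end{equation}
Also $|E|_k\leq C_k|F|_{k+1}$.

\mh{Induction hypotheses}
Let $m=250$ and $F_0=\id$. We construct smooth maps $F_j\colon S\to\cc^n$, with errors $E_j$. Put
\[
t_j=\RE F_j^n,\qquad U_j=\{t_j<\rho_j\},\qquad
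K_{j,k}=\sup_{U_j}e^{-\phi_j(t_j)}|F_j|_k.
\]
The hypotheses are
\begin{equation}\label{ind}
\|F_j-\id\|_{S,4}\leq(1-2^{-j})\epsilon_0,\qquad
|E_j|\leq e^{-\phi_j(t_j)}\ \text{on }U_j,\qquad K_{j,m}\leq1.
\end{equation}
The first one implies $U_j\subset\Sigma$. We choose $\mu_0$ large, as required below, and then $\kappa$ so small that \eqref{ind} holds for $j=0$.

Assume \eqref{ind} for some $j$. Write $F,E,\lambda,t,\phi$ for $F_j,E_j,\lambda_j,t_j,\phi_j(t_j)$. On a ball of radius $4/\lambda$ the oscillation of $\phi$ is bounded by an absolute constant. So we may use \eqref{interp} on such balls as if $\phi$ were constant.

\mh{The linear step}
Interpolating between $|E|\leq e^{-\phi}$ and $|E|_{m-1}\leq Ce^\phi$, we get $|E|_1\lesssim e^{-0.9\phi}$ where $t<\rho_j-2/\lambda$. On this set, by \eqref{quad} and \eqref{absorb},
\[
|\dbm E|\leq C\lambda^se^{-1.9\phi}\leq e^{-\mu_j-\frac32\lambda(\rho_j-t)}.
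\]
Apply Proposition~\ref{key} with $\rho=\rho_j-2/\lambda$ and $\epsilon=e^{-\mu_j}$. Where $t\leq\rho_j-22/\lambda$, we obtain $E_\alpha=X_\alpha u+R_\alpha$ and
\begin{equation}\label{uR}
|u|\lesssim e^{-\phi},\qquad
|R|\lesssim e^{-\mu_j-\frac32\lambda(\rho_j-t)},\qquad
|u|_k\lesssim K_{j,k+4}e^\phi.
\end{equation}
In particular $|u|_{m-4}\lesssim e^\phi$. As $1-8/(m-4)>0.9$, interpolation gives
\begin{equation}\label{u4}
|u|_4\lesssim e^{-0.9\phi}\qquad\text{where }t\leq\rho_j-24/\lambda.
\end{equation}

\mh{Smoothing}
Take a partition of unity $\{\chi_i\}$ on $S$ with bounded overlap, with $\supp\chi_i\subset B(x_i,1/\lambda)$ and $|\chi_i|_k\leq C_k\lambda^k$. Keep only the indices $i$ for which $t(x_i)\leq\rho_j-30/\lambda$. For these, \eqref{uR} and \eqref{u4} hold on $B_i=B(x_i,2/\lambda)$. Moreover $\sum\chi_i=1$ where $t<\rho_j-32/\lambda$.

Fix a chart containing $\Sigma$. Fix $\vartheta\in C_0^\infty(\rr^{2n-1})$ with integral $1$ and vanishing moments of orders $1,\dots,m$. Let $J_i$ be convolution in this chart with $\theta_i^{2n-1}\vartheta(\theta_i\,\cdot)$, where
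\[
\theta_i=e^{\phi(x_i)/80}.
\]
By \eqref{absorb}, $\theta_i/\lambda$ is as large as we wish. Hence, on $\supp\chi_i$,
\begin{gather*}
|J_iu|_4\leq C\|u\|_{B_i,4},\qquad
|J_iu|_k\leq C_k\theta_i^4\|u\|_{B_i,k-4}\quad(k\geq4),\\
|u-J_iu|_1\leq C\theta_i^{5-m}\|u\|_{B_i,m-4}.
\end{gather*}
The map $v=v_j=\sum\chi_iJ_iu$ is smooth on $S$ and supported in $U_j$. Since $(m-5)/80>3$, we obtain
\begin{gather}
|v|_4\lesssim e^{-0.9\phi},\qquad
|v|_k\lesssim K_{j,k}e^{\frac{21}{20}\phi}\quad(k\geq4),\label{vest}\\
|u-v|_1\lesssim e^{-2\phi}\qquad\text{where }t<\rho_j-32/\lambda.\label{uv}
\end{gather}

\mh{The new embedding}
Put $F_{j+1}=F-v$. By \eqref{vest} and \eqref{absorb},
\[
\|v\|_{S,4}\leq\min\{2^{-j-1}\epsilon_0,\ 1/\lambda\}.
\]
This gives the first part of \eqref{ind} for $j+1$. It also gives $|t_{j+1}-t|\leq1/\lambda$, so replacing $t$ by $t_{j+1}$ changes the weights by bounded factors. Since $\lambda(\rho_j-\rho_{j+1})=\mu_j/4\geq33$, we have $t<\rho_j-32/\lambda$ on $U_{j+1}$.

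By \eqref{LX}, on $U_{j+1}$,
\[
L_\alpha F_{j+1}=R_\alpha-\sum_lE_\alpha^lY_lu+L_\alpha(u-v).
\]
By \eqref{u4} and \eqref{uv}, the last two terms are $\lesssim e^{-1.9\phi}$. So they satisfy the bound for $R$ in \eqref{uR}. By \eqref{par1},
\[
|E_{j+1}|\lesssim e^{-\mu_j/24}e^{-\phi_{j+1}(t_{j+1})}.
\]
With \eqref{absorb}, this proves the second part of \eqref{ind}.

Since $\frac{16}{15}-\frac{21}{20}=\frac1{60}$, estimates \eqref{vest} and \eqref{par2} give
\begin{equation}\label{high}
K_{j+1,k}\leq C_k\lambda_j^{s_k}e^{-\mu_j/60}K_{j,k},\qquad k\geq4.
\end{equation}
For $k=m$ and large $\mu_0$ this proves the third part, and the induction is complete. No $k>m$ has entered the choice of $\mu_0$.

\mh{Convergence}
For each $k\geq4$, the factor in \eqref{high} is less than $1$ for all large $j$. Hence $\sup_jK_{j,k}<\infty$. Let $V=S\cap\{\RE z^n<0\}$. The balls $B(x,1/\lambda_j)$ with $x\in V$ lie in $U_j$. On these balls we interpolate between the bounds \eqref{vest} for $|v_j|$ and for $|v_j|_{4k}$. Since $\frac34\cdot0.9-\frac14\cdot\frac{21}{20}>0.4$, we get
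\[
\|v_j\|_{V,k}\leq C_k'\lambda_j^{s_k'}e^{-0.4\mu_j},\qquad k\geq1,
\]
with constants independent of $j$. Thus $F_j$ converges in $C^\infty(V)$. The limit $F_\infty$ is an embedding by the first part of \eqref{ind}, and $L_\alpha F_\infty=0$ on $V$ by the second. \qed

\appendix

\section{Single layer potentials}

The following estimate is classical for non-integer $a$. We give a proof that includes the Zygmund classes. Write $z=(x,y)\in\rr^{2n-1}\times\rr$. Let $h$ be a real function on a ball in $\rr^{2n-1}$, and let $g$ be supported in the concentric ball of half the radius. Put
\[
\mathcal Sg(z)=\int|z-(\xi,h(\xi))|^{2-2n}g(\xi)\,d\xi.
\]
Let $\delta>0$ be the distance from $z$ to the graph of $h$, with $z$ in a bounded set.

\begin{lemma}\label{layer}
Let $0<a<\infty$, $h\in C^2\cap\Lambda^{a+1}$ and $g\in\Lambda^a$. For integers $k>a+2$,
\[
|\mathcal Sg|_k\leq C\|g\|_{\Lambda^a}\delta^{a+1-k}.
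\]
If $a\leq1$, the constant depends on $h$ only through a bound for its $C^2$ norm.
\end{lemma}

\begin{proof}
We may assume that $\|g\|_{\Lambda^a}=1$ and that $\delta$ is small. It suffices to estimate $\nabla^k\mathcal Sg$, because the lower derivatives follow by integration in $y$. Direct integration gives
\begin{equation}\label{triv}
|\nabla^k\mathcal Sg|\leq C\|g\|_{L^\infty}\delta^{1-k},\qquad k\geq2.
\end{equation}

For $g\in C^1$, integration by parts gives, with $h_i=\pd_ih$,
\[
\pd_{x_i}\mathcal Sg=\mathcal S(\pd_ig)-\pd_y\mathcal S(h_ig).
\]
Using this twice in the equation $\Delta\mathcal Sg=0$, we find
\[
\pd_y^2\mathcal S\bigl((1+|\nabla h|^2)g\bigr)
=\sum_i\bigl\{\pd_y\mathcal S(\pd_i(h_ig))-\pd_{x_i}\mathcal S(\pd_ig)\bigr\}.
\]
By these two identities, every second derivative of $\mathcal Sg$ is a finite sum of first derivatives of potentials
\begin{equation}\label{reduce}
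\mathcal S\bigl(\pd_i(bg)\bigr),
\end{equation}
where each $b$ is a smooth function of $\nabla h$.

Let $a\leq1$ and fix $z$. Let $g_\delta$ be the mollification of $g$ at scale $\delta=\delta(z)$ by an even kernel. Then $|g-g_\delta|\leq C\delta^a$, and $\|g_\delta\|_{C^c}\leq C\delta^{a-c}$ for $c>a$. By \eqref{triv}, the contribution of $g-g_\delta$ has the required size.

If $a<1$, then $|\pd_i(bg_\delta)|\leq C\delta^{a-1}$, and \eqref{triv} and \eqref{reduce} finish the proof. If $a=1$, write $\pd_i(bg_\delta)=(\pd_ib)g_\delta+b\,\pd_ig_\delta$. The first term is bounded, and the second has $C^{1/2}$ norm at most $C\delta^{-1/2}$. Apply \eqref{triv} to the first and the case $a=1/2$ to the second, with $k-1$ derivatives. Each gives $C\delta^{2-k}$.

If $a>1$, then $\pd_i(bg)\in\Lambda^{a-1}$, and \eqref{reduce} reduces the assertion for $(a,k)$ to that for $(a-1,k-1)$.
\end{proof}

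\section{Sharpness of Theorem~\ref{main}}\label{examples}

Both examples have rank one and live on the hyperquadric $y^n=|z'|^2$. If $A$ is a continuous nonvanishing solution, then a local branch of $u=-\log A$ satisfies $\dbm u=\omega$.

\mh{The dimension}
For $n=2$ the integrability condition is empty, and $\dbm$ is Lewy's operator. There is a smooth $\omega$ for which $\dbm u=\omega$ has no distribution solution near $0$; see~\cite{Le,Ho1}. So no $A$ exists.

\mh{The exponent}
We adapt Stein's example for $\db$ on the ball; compare~\cite[\S2]{Go3}. Let $0\leq a<\infty$, and put
\[
w=-iz^n=|z'|^2-ix^n,\qquad \omega=w^{a+i}\,d\ov{z^1}.
\]
Then $\omega$ is closed and locally bounded, and it is of class $\Lambda^a$ if $a>0$. Suppose that there is a nonvanishing solution $A\in\Lambda^b$ near $0$. The function $u-\ov{z^1}w^{a+i}$ is continuous and CR. By~\cite{BT}, it is a uniform limit of holomorphic polynomials near $0$. Integrating over the circle $|z^1|=s$, $z^2=\dots=z^{n-1}=0$, $z^n=x+is^2$, we get
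\[
\oint u\,dz^1=2\pi i\,s^2(s^2-ix)^{a+i}.
\]
Fix an integer $k>b$. Choose $c>0$ so that the $k$-th difference of $(1-ix)^{a+i}$ at $0$ with step $c$ is nonzero. Now take the $k$-th difference of both sides in $x$, at $0$ and with step $cs^2$. On the left we get $O(s^{1+2b})$. On the right the modulus is a nonzero constant times $s^{2+2a}$. Letting $s\to0$ gives $b\leq a+1/2$.

\end{document}
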